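\documentclass[11pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}

\begin{document}

\title{Finding weighted minimum cuts with a linear number of cut queries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a randomized algorithm that finds an exact global minimum cut of an $n$-vertex graph with arbitrary nonnegative real weights using $\Oh(n)$ cut queries. Such a bound was previously known for simple graphs only. We first reduce the problem to sampling edges in proportion to their weights, and then show how to sample at a constant amortized cost per edge. A matching lower bound shows that the bounded-error query complexity of the problem is $\Theta(n)$.
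\end{abstract}

\section{Introduction}

Finding a minimum cut is one of the basic problems of combinatorial optimization.
Let $G$ be an undirected graph on a set $V$ of $n\ge 2$ vertices, with nonnegative real edge weights.
The \emph{weight} of a set $S\subseteq V$ is the total weight of the edges with exactly one endpoint in $S$.
A \emph{minimum cut} is a nonempty proper subset of $V$ of the least weight.

In the \emph{cut query} model, an algorithm knows $V$, but it does not see the edges.
It may ask for the weight of any set $S$, and it pays only for the number of these questions.
The model is motivated by the minimization of symmetric submodular functions given by an evaluation oracle.
Cut functions are the standard examples of such functions, and weighted minimum cut has been studied as a candidate for a superlinear lower bound~\cite{GPRW,LLSZ}.
We review the known results in the order of increasing generality.

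\paragraph{Connectivity.}
A spanning forest can be found by binary search with $\Oh(n\log n)$ queries~\cite{Harvey}.
Apers et al.~\cite{Apers} reduced this to $\Oh(n)$ expected queries for simple graphs, and Liao and Chakrabarty~\cite{LC} did the same for weighted graphs.
The latter bound is optimal for zero-error algorithms~\cite{AL}.

\paragraph{Simple graphs.}
Rubinstein, Schramm, and Weinberg~\cite{RSW} found a minimum cut of a simple unweighted graph with $\Oh(n\log^3 n)$ queries, and Apers et al.~\cite{Apers} improved this to $\Oh(n)$.
Both algorithms are randomized, and both use contraction arguments that are specific to simple graphs.
A bounded-error lower bound of $\Omega(n\log\log n/\log n)$ follows from the work of Assadi and Dudeja~\cite{AD}.

\paragraph{Weighted graphs.}
Mukhopadhyay and Nanongkai~\cite{MN} gave a randomized algorithm making $n\log^{\Oh(1)}n$ queries.
Following Karger~\cite{Karger}, they sparsify the graph, pack spanning trees, and search the cuts that contain at most two edges of a tree.
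Logarithmic factors are lost both in obtaining the trees and in searching them.
For a single given tree, Lee~\cite{Lee} recently obtained an $\Oh(n\log n)$ bound by adapting the method of Gawrychowski, Mozes, and Weimann~\cite{GMW}.
He also gave a deterministic minimum cut algorithm with $n^{3/2}\log^{\Oh(1)}n$ queries.
Deterministic algorithms need at least $2n-2$ queries for infinitely many $n$~\cite{LLSZ}.
The lack of an $\Oh(n)$ algorithm for weighted graphs was pointed out in~\cite{LC}, and to our knowledge the question has remained open.

\subsection{Our results}

We determine the bounded-error complexity of the weighted problem up to a constant factor.

\begin{theorem}\label{thm:main}
There is a randomized algorithm that makes $\Oh(n)$ cut queries to an $n$-vertex graph with nonnegative real weights, and returns a minimum cut with probability at least $2/3$.
\end{theorem}

\begin{theorem}\label{thm:lower}
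Every randomized algorithm that returns a minimum cut of each such graph with probability at least $2/3$ makes at least $\frac23(n-1)-1$ cut queries in the worst case.
\end{theorem}

In particular, graph cut functions cannot give a superlinear randomized lower bound for symmetric submodular minimization.
Only queries are counted here: the computation between them is not polynomial, and the constants are very large.

Several ingredients come from earlier work.
Our contraction step combines Karger's use of tree packings~\cite{Karger} with a density argument in the style of Matula~\cite{Matula}.
Comparing tree edges through the parities of the edges that cover them is the cycle space technique of Pritchard and Thurimella~\cite{PT}; Nadara et al.~\cite{NRSS} pair it, as we do, with contractions that shrink the graph geometrically.
We turn the parities into an Euler tour as in the algorithm of Christofides~\cite{Chr}.
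Building a tree from partial forests, and finishing with a search of vertex orders, also appear in the sequential minimum cut algorithms of Gholami and Hajiaghayi~\cite{GH}, which read all the edges.
Finally, our sampler narrows down sets of candidates as in the adaptive sparse recovery of Indyk, Price, and Woodruff~\cite{IPW}.
Their method pays a $\log\log$ factor per item.
We avoid it by letting different stages share queries, which is a form of superposition coding~\cite{Cover}.

\subsection{Organization of the work}

Section~\ref{sec:reduction} derives Theorem~\ref{thm:main} from a sampling theorem.
Section~\ref{sec:locate} shows how to locate the large coordinates of a vector with a constant number of queries each.
Section~\ref{sec:sample} uses this to prove the sampling theorem.
Section~\ref{sec:lower} contains the proof of Theorem~\ref{thm:lower}, and Section~\ref{sec:open} lists open problems.

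\section{Preliminaries}

\paragraph{Graphs and queries.}
We write $w(e)$ for the weight of an edge, $\delta(S)$ for the set of edges leaving $S$, and $\lambda$ for the weight of a minimum cut.
Edges have positive weights, and all degrees are weighted.
For disjoint sets $A$ and $B$, the weight between them is
\[ w(A,B)=\tfrac12\big(w(\delta(A))+w(\delta(B))-w(\delta(A\cup B))\big). \]
In the upper bound, a \emph{query} to a graph means an evaluation of $w(A,B)$.
Such queries are also available in induced subgraphs and in contractions.
A contraction retains the original edges between different vertices, although a query only sees their total weight.
By repeated halving, we can draw an edge between $A$ and $B$ with probability proportional to its weight using $\Oh(1+\log|A|+\log|B|)$ queries.

\paragraph{Tree packings.}
A vertex set of an unweighted multigraph is \emph{$t$-packed} if it induces a subgraph with $t$ edge-disjoint spanning trees.
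By the theorem of Tutte and Nash-Williams~\cite{Tutte,NW}, this holds exactly when, for every partition of the set into $p$ parts, at least $t(p-1)$ edges join different parts.

\begin{lemma}\label{lem:packed}
The maximal $t$-packed sets of an $N$-vertex multigraph partition its vertices, and at most $tN$ edges join different sets.
\end{lemma}
\begin{proof}
Singletons are $t$-packed.
If $A$ is $t$-packed and $B\supseteq A$ becomes $t$-packed after contracting $A$, then $B$ is $t$-packed, since the trees can be joined in pairs.
Hence the union of two intersecting $t$-packed sets is $t$-packed, and contracting the maximal sets leaves no $t$-packed set of size at least two.
If more than $tN$ edges were left, we could take a minimal set $A$ with $|A|\ge2$ spanning at least $t(|A|-1)$ of them.
By minimality it would satisfy the partition condition, a contradiction.
\end{proof}

\paragraph{Samples.}
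For a multiset $R$ of edges, $R(e)$ is the multiplicity of $e$, and $R-e$ is $R$ with one copy of $e$ removed.

\begin{definition}
A random multiset $R$ of edges from a set $E'$ is a \emph{$(\rho,\varepsilon)$-sample} of $E'$ if, for every $e\in E'$ and every function $f$ from multisets to $[0,1]$,
\begin{align}
\E\, R(e)&\ge 0.99\,\rho\, w(e), \tag{S1}\label{S1}\\
\E\big[R(e)f(R-e)\big]&\le \rho\, w(e)\big(\E f(R)+\varepsilon\big). \tag{S2}\label{S2}
\end{align}
\end{definition}

Condition \eqref{S2} is a weak form of independence: drawing $e$ says little about the rest of the sample.
Independent Poisson multiplicities with means $\rho w(e)$ form a $(\rho,0)$-sample, by the Mecke formula~\cite{LP}.
The union of independent $(\rho,\varepsilon)$-samples of disjoint edge sets is a $(\rho,\varepsilon)$-sample.

Suppose that we have a sample of a graph in which parallel edges have been merged into bundles.
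We \emph{lift} it by replacing each copy of a bundle, independently, with one of its edges drawn in proportion to weight.
This preserves \eqref{S1}.
It also preserves \eqref{S2}, as one sees by applying \eqref{S2} to the expectation of $f$ over the lifting.

\section{Reduction to edge sampling}\label{sec:reduction}

In this section, we prove Theorem~\ref{thm:main} from the following statement, whose proof occupies Sections~\ref{sec:locate} and~\ref{sec:sample}.

\begin{theorem}\label{thm:sampling}
There is a constant $K\ge1$ with the following property.
Let $V_1,\dots,V_N$ be disjoint nonempty vertex sets in an $n$-vertex graph, and let $E'\ne\emptyset$ consist of the edges joining different sets.
For an integer $q\ge1$ and a rate $\rho\le 10qN/w(E')$, a $(\rho,1/q)$-sample of $E'$ can be drawn in either of two modes:
\begin{itemize}
\item \emph{coarse}: with $\Oh(q^KN)$ expected queries, learning only which two sets each sampled edge joins;
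\item \emph{fine}: with $\Oh(q^KN'\log(2n/N'))$ expected queries for any chosen $N'\in[N,n]$, learning the sampled edges themselves.
\end{itemize}
\end{theorem}

We will grow a spanning tree that is likely to contain at most two edges of a fixed minimum cut.
The tree is built in rounds, and an edge may survive for many of them.
To avoid paying for it in every round, we charge the probability of choosing an edge to the probability that it disappears.

\subsection{One round}

Let $H$ be a contraction of $G$ with known degrees, total weight $W>0$, and average degree $d$.
A \emph{round} with an integer parameter $q\ge100$ proceeds as follows.
\begin{enumerate}
\item Sort the vertices by decreasing degree, and let $U$ be the shortest prefix such that the other degrees sum to at most $W/50$.
Put $N=|U|$. Find the total weight $W_U$ of $H[U]$ with $N$ queries, and note that $W_U\ge0.98W$.
\item Draw a $(\rho,1/q)$-sample $R$ of the edges of $H[U]$, where $\rho=10qN/W_U$.
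\item Choose $t\in\{8q+1,\dots,9q\}$ uniformly.
In each maximal $t$-packed set of the multigraph $(U,R)$, fix $t$ edge-disjoint spanning trees and choose one uniformly.
Contract the union $F$ of the chosen trees.
\end{enumerate}
An edge of $H$ is \emph{absorbed} if it becomes a loop. Let $s(e)$ be the probability that $e$ is absorbed.

\begin{lemma}\label{lem:round}
Every edge $e$ of $H$ satisfies
\[ \Pr[e\in F]\le \frac{2.56}{d}\,w(e)\Big(s(e)+\frac2q\Big). \]
Moreover, with probability at least $1/40$, the absorbed edges weigh at least $W/40$.
\end{lemma}
\begin{proof}
Only edges of $H[U]$ can be chosen or absorbed, so let $e$ be such an edge.
Let $s_t(e)$ be the probability that its endpoints lie in a common $t$-packed set, so that $s(e)$ is the average of $s_t(e)$ over $t$.
Let $I(e)$ count the copies of $e$ in $R$ lying inside a $t$-packed set.
Removing one such copy leaves that set $(t-1)$-packed.
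Thus \eqref{S2} gives $\E[I(e)\mid t]\le\rho w(e)(s_{t-1}(e)+1/q)$.
The differences $s_{t-1}(e)-s_t(e)$ telescope, so their average is at most $1/q$. Therefore
\begin{equation}\label{eq:inside}
\E\, I(e)\le\rho\, w(e)\big(s(e)+2/q\big).
\end{equation}
Each copy counted by $I(e)$ enters $F$ with probability at most $1/(8q)$.
The first claim follows, because $\rho/(8q)=1.25N/W_U\le 2.5/(0.98d)\le2.56/d$.

By \eqref{S1} and Lemma~\ref{lem:packed}, we have $\sum_e\E I(e)\ge 9.9qN-9qN=0.09\rho W_U$.
Together with \eqref{eq:inside}, this gives $\sum_e w(e)s(e)\ge0.07W_U\ge W/20$.
The absorbed weight never exceeds $W$, which implies the second claim.
\end{proof}

\subsection{Growing a tree}

The procedure \textsc{Grow} starts from $G_0=G$ and performs rounds until no edges remain.
Let $G_r$ be the graph before round $r$, and let $n_r$, $W_r$, and $d_r=2W_r/n_r$ be its number of vertices, total weight, and average degree.
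Round $r$ uses the parameter
\[ q_r=\big\lceil q_*\,(n/n_r)^{1/(2K)}\big\rceil, \]
where $q_*\ge100$ is a constant fixed in Lemma~\ref{lem:crossing}.
All rounds use the same mode, and in the fine mode we take $N'=n_r$.
Maintaining the degrees costs $\Oh(n)$ queries in total, as only new vertices have to be queried.
If $G$ is connected, the chosen edges form a spanning tree.
Otherwise, the procedure ends with several vertices, each of which is a cut of weight zero.

Call round $r$ \emph{productive} if $W_{r+1}\le\frac{39}{40}W_r$.
If $Y_r\ge0$ is determined before round $r$, then Lemma~\ref{lem:round} gives
\begin{equation}\label{eq:productive}
\E\sum_r Y_r\le 40\;\E\sum_{r\text{ productive}}Y_r.
\end{equation}
When $G$ is connected, we put $x_r=2W_r/(\lambda n)$.
In every round $d_r\ge\lambda$, and so $n_r/n\le\min(1,x_r)$.

\begin{lemma}\label{lem:crossing}
Let $S$ be a minimum cut of a connected graph, and let $\Lambda\ge\lambda$.
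The expected number of edges of $\delta(S)$ chosen in rounds with $d_r\ge\Lambda$ is at most $2.56\lambda/\Lambda+0.01$.
\end{lemma}
\begin{proof}
Sum the bound of Lemma~\ref{lem:round} over these rounds and over the surviving edges of $\delta(S)$.
An edge is absorbed only once, so the terms containing $s(e)$ contribute at most $2.56\lambda/\Lambda$.
The other terms of round $r$ contribute at most
\[ \frac{5.12\,\lambda}{d_rq_r}=\frac{5.12\,n_r}{n\,x_r\,q_r}\le\frac{5.12}{q_*}\min\big(x_r^{1/(2K)},\,1/x_r\big). \]
The values $x_r$ decrease geometrically along the productive rounds.
By \eqref{eq:productive}, the expected sum of these terms is $\Oh(1/q_*)$, and we choose $q_*$ to make it at most $0.01$.
\end{proof}

\begin{lemma}\label{lem:growcost}
In the coarse mode, \textsc{Grow} makes $\Oh(n)$ expected queries.
The same holds in the fine mode if $G$ is connected and its average degree is at most $10^4\lambda$.
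\end{lemma}
\begin{proof}
In the fine mode, the expected cost of round $r$ is $\Oh(\sqrt{nn_r}\log(2n/n_r))=\Oh(nx_r^{1/3})$.
As $x_r\le10^4$, the claim follows from \eqref{eq:productive}.

In the coarse mode, the expected cost of round $r$ is $\Oh(N_r\sqrt{n/n_r})$, where $N_r$ is the size of its set $U$.
Let $\Delta$ be the least degree in $U$, so that $N_r\Delta\le2W_r$.
Let $r'$ be the first index with $W_{r'}\le W_r/200$.
By the choice of $U$, the vertices of $G_r$ of degree at most $\Delta$ have total degree above $W_r/50$.
Those that are still unmerged in $G_{r'}$ have kept their degrees, so they account for at most $2W_{r'}\le W_r/100$.
Hence at least $W_r/(100\Delta)\ge N_r/200$ vertices have been merged, and $n_r-n_{r'}\ge N_r/400$.
It follows that
\[ N_r\sqrt{n/n_r}\le400\sum_{j=n_{r'}+1}^{n_r}\sqrt{n/j}. \]
Fix $j$, and let $u$ be the last index with $n_u\ge j$.
The sum for round $r$ contains $j$ only if $r\le u<r'$, and then $W_u\le W_r<200W_u$.
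Only $\Oh(1)$ productive rounds satisfy this.
Since $\sum_{j\le n}\sqrt{n/j}\le2n$, we are done by \eqref{eq:productive}.
\end{proof}

\subsection{From a tree to an order}

We do not search all the cuts that contain two edges of the tree.
Instead, we use one more sample to turn the minimum cut into an interval.

\begin{lemma}\label{lem:order}
Let $S$ be a minimum cut of a connected graph, and let $T$ be a fixed spanning tree with at most two edges in $\delta(S)$.
Let $R$ be a $(\rho,0.01)$-sample of all the edges, where $2\le\rho\lambda\le200$.
From $T$ and $R$ one can compute, without queries, a vertex order $v_1,\dots,v_n$ in which the side of the cut not containing $v_1$ is an interval with probability $\Omega(1)$.
\end{lemma}
\begin{proof}
Keep each element of $R$ independently with probability $1/2$, obtaining $R'$.
The \emph{fundamental cut} of an edge $e\in T$ consists of the edges between the two components of $T-e$.
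Form a multigraph from $T$, from $R'$, and from a second copy of each $e\in T$ whose fundamental cut contains an even number of elements of $R'$.
Every fundamental cut contains an even number of edges of this multigraph.
Every cut is a symmetric difference of fundamental cuts, so all degrees are even.
We list the vertices in the order of their first visits on an Euler tour.
It suffices to show that the multigraph has exactly two edges in $\delta(S)$ with probability $\Omega(1)$.

By \eqref{S2} with $f=1$, the expected number of elements of $R$ in $\delta(S)$ is at most $202$.
Hence there are at most $1000$ of them with probability at least $0.79$.

\emph{One tree edge.}
Suppose that $T\cap\delta(S)=\{e\}$.
With probability $\Omega(1)$, the multiset $R'$ avoids $\delta(S)$.
Then $e$ is doubled, and its two copies are the only edges in the cut.

\emph{Two tree edges.}
Suppose that $T\cap\delta(S)=\{e_1,e_2\}$.
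Let $P_1,P_0,P_2$ be the components of $T-e_1-e_2$, where $e_i$ joins $P_0$ with $P_i$.
Then $\delta(S)=\delta(P_0)$.
Let $X$ be the set of edges between $P_1$ and $P_2$.
From $2\lambda\le w(\delta(P_1))+w(\delta(P_2))=\lambda+2w(X)$, we get $\nu:=\rho w(X)\ge1$.
Let $Z$ count the elements of $R$ in $X$, and let $p=\Pr[Z\ge1]$.
Sum \eqref{S1} and \eqref{S2} over $X$, with $f$ indicating that a multiset meets $X$. This gives
\[ 0.99\nu\le\E Z\le p+\E\big[Z\cdot\mathbf 1_{Z\ge2}\big]\le p+\nu(p+0.01), \]
so $p\ge0.49$.
Thus, with probability at least $1/4$, the sample meets $X$ and has at most $1000$ elements in $\delta(S)$.
Given this, with probability at least $2^{-1001}$, the multiset $R'$ avoids $\delta(S)$ and has an odd number of elements in $X$.
The fundamental cuts of $e_1$ and $e_2$ contain $X$ and are contained in $X\cup\delta(S)$.
So neither edge is doubled, and they are the only edges in the cut.
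\end{proof}

The weights of intervals form a partial Monge matrix, as observed in~\cite{MN}.
A \emph{Monge staircase matrix} has a prefix of each row defined, the prefixes do not get longer down the rows, and $A_{ia}+A_{i'a'}\le A_{ia'}+A_{i'a}$ whenever $i<i'$, $a<a'$, and the four entries are defined.

\begin{theorem}[Chan~\cite{Chan}]\label{thm:chan}
The row minima of an $n\times n$ Monge staircase matrix can be found by a Las Vegas algorithm that inspects $\Oh(n)$ entries in expectation.
\end{theorem}

Let $A_{ia}$ be the weight of the set $\{v_{i+1},\dots,v_{n+1-a}\}$, for $i,a\ge1$ with $i+a\le n$.
The Monge inequality for $A$ is the submodularity of the cut function.
Hence a lightest interval avoiding $v_1$ can be found with $\Oh(n)$ expected queries.

\subsection{The algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
One attempt consists of four steps.
\begin{enumerate}
\item Run \textsc{Grow} on $G$ in the coarse mode. If several vertices remain, return one of them.
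\item Put $\hat\lambda=\min_r d_r$, where $r$ ranges over the rounds. Let $G'$ be the first graph $G_r$ with $d_r\le100\hat\lambda$.
\item Regard $G'$ as a new input graph, and run \textsc{Grow} on it in the fine mode to get a spanning tree $T$.
\item Draw a $(200/\hat\lambda,0.01)$-sample of $G'$, compute the order of Lemma~\ref{lem:order}, and return a lightest interval avoiding the first vertex.
\end{enumerate}
The sample in Step 4 is supplied by Theorem~\ref{thm:sampling} with singleton sets and $q=1000$.
Steps 1 and 4 make $\Oh(n)$ expected queries, and Step 1 solves the disconnected case.

Let $G$ be connected, and fix a minimum cut $S$.
Let $\mathcal A$ be the event that no round of Step 1 with $d_r\ge100\lambda$ chooses an edge of $\delta(S)$.
By Lemma~\ref{lem:crossing}, $\Pr[\mathcal A]\ge0.96$.
Assume that $\mathcal A$ holds.
Some round chooses an edge of $\delta(S)$, so $\lambda\le\hat\lambda<100\lambda$.
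All rounds preceding $G'$ have $d_r>100\hat\lambda\ge100\lambda$, so $S$ is a union of vertices of $G'$.
Thus $G'$ has minimum cut weight $\lambda$ and average degree at most $10^4\lambda$.
By Lemma~\ref{lem:growcost}, Step 3 makes $\Oh(n)$ expected queries.

The number $|T\cap\delta(S)|$ is at least $1$, and by Lemma~\ref{lem:crossing} its expectation is at most $2.57$.
It is therefore at most $2$ with probability at least $1/5$.
The rate in Step 4 satisfies $2\le\rho\lambda\le200$, so Lemma~\ref{lem:order} applies.

We have shown that, with probability $\Omega(1)$, the event $\mathcal A$ holds and the attempt returns a minimum cut.
The expected cost given $\mathcal A$ is $\Oh(n)$.
By Markov's inequality, the success probability remains $\Omega(1)$ if we abort the attempt after a sufficiently large multiple of $n$ queries.
We make a sufficiently large constant number of attempts, query the returned cuts, and output the lightest one.
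\end{proof}

\section{Locating large coordinates}\label{sec:locate}

This section concerns an unknown vector $x\in\RR_{\ge0}^L$.
A \emph{ternary query with error $\eta$} specifies $a\in\{-1,0,1\}^L$ and returns an arbitrary number within $\eta$ of $\langle a,x\rangle$.
We measure the size of $x$ by
\[ \Phi(x)=\sum_j\varphi(x_j),\qquad\text{where }\varphi(z)=(1+z^2)^{1/4}-1. \]
For $z\ge0$, we have $\frac16\min(1,z^2)\le\varphi(z)\le\min(z^2,\sqrt z)\le z$.
The function $\varphi(\sqrt z)$ is concave, so $\varphi(\|x\|_2)\le\Phi(x)$.
Also $|\varphi'|,|\varphi''|\le1$, and hence for $z_i\ge0$,
\begin{equation}\label{eq:smooth}
\Big|\varphi\Big(\sum_i z_i\Big)-\sum_i\varphi(z_i)\Big|\le\sum_{i<i'}z_iz_{i'}.
\end{equation}
We need two classical tools.

\begin{theorem}[CountSketch~\cite{CCF}]\label{thm:cs}
For $y\in\RR^L$, one can use $\Oh(s\log(L/\beta))$ ternary queries with error $\eta$ to estimate all entries of $y$, with probability at least $1-\beta$, to within $\|y_{-s}\|_2/\sqrt s+\eta$.
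Here $y_{-s}$ is $y$ without its $s$ entries of the largest absolute value.
\end{theorem}

The term $\eta$ is justified by the fact that each estimate is a median of signed answers.

\begin{theorem}[Erd\H os~\cite{Erdos}]\label{thm:lo}
If at least $s$ entries of $y$ have absolute value at least $a>0$, and $\sigma$ is a uniform sign vector, then $\Pr[\,|\langle\sigma,y\rangle|\le t\,]=\Oh((1+t/a)/\sqrt s)$.
\end{theorem}

Our goal is the following statement. The constants in this section may depend on $D$ and $\beta$.

\begin{theorem}\label{thm:locate}
Fix an integer $D\ge1$ and $\beta>0$.
Given $k\ge1$ with $L\le k^D$, one can make $\Oh(k)$ ternary queries with error $1/k$ and output $\Oh(k)$ indices so that the following holds.
If $\Phi(x)\le k$, then each fixed $j$ with $1\le x_j\le3$ is output with probability at least $1-\beta$.
\end{theorem}

We hash the coordinates into $\Oh(k)$ buckets and narrow each bucket down in stages.
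One stage takes a constant number of queries per bucket, but there are about $\log\log k$ stages.
We therefore let each query serve all stages at once, for different buckets.
A higher stage handles so many buckets together that it can treat the lower stages as noise.
A lower stage waits until the buckets in the higher stages are finished, and then subtracts their contribution.

\subsection{Cells and the schedule}

Let $g_1$ be a sufficiently large integer constant, and let $g_{r+1}=g_r^{100}$.
If $k<g_1^2$, we output all indices.
Otherwise, let $\ell$ be the largest index with $g_\ell\le\sqrt k$.
Let $m$ be the least multiple of $g_\ell$ that is at least $18g_1^{30}k$.

Assign the coordinates independently and uniformly to $m$ \emph{buckets}, which are the \emph{cells} of depth $0$.
For $1\le r<\ell$, split each cell of depth $r-1$ in the same random way into $g_{r+1}^{30}$ \emph{children}.
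A cell $Q$ of depth $\ell-1$ has $L$ children, the $j$th being $Q\cap\{j\}$.
Since $k<g_\ell^{200}$, a cell of depth $r-1$ always has at most $g_r^{D'}$ children, where $D'=3000D$.
Give each coordinate an independent uniform sign $\chi_j$, and define the \emph{value} of a cell as $y(Q)=\sum_{j\in Q}\chi_jx_j$.
A ternary query to the values of disjoint cells is a ternary query to $x$.

Initially, every bucket is \emph{active} and is its own \emph{current cell}.
In stage $r$, an active bucket selects a child of its current cell, which has depth $r-1$.

Partition the buckets into \emph{cohorts} of $g_\ell$ consecutive buckets, numbered from $1$.
Time is divided into integer \emph{slots}, and stage $r$ of cohort $i$ takes place in slot $i-2^{\ell-r}$.
In each slot we make $Cg_\ell$ \emph{shared queries}, where $C=25(D'+7)$.
A cohort in stage $r$ is partitioned into \emph{groups} of $g_r$ consecutive buckets.
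Its $a$th group takes part in the $a$th block of $Cg_r$ consecutive queries of the slot.
Two groups \emph{overlap} if they take part in a common query.
The blocks are nested, so a group overlaps at most one group of each higher stage.

For a group, let $y$ be the vector of the values of all children of the current cells of its active buckets.
The group contributes $\langle\sigma,y\rangle$ to each of its queries, with a fresh uniform sign vector $\sigma$ every time.
A shared query asks for the sum of the contributions of its groups.
These groups belong to different cohorts, so the query is ternary.

The answers are not used at once.
For $r<\ell$, stage $r$ of a cohort is \emph{resolved} just before the slot of its stage $r+1$.
Stage $\ell$ is resolved immediately after its own slot, and this finishes the cohort.
Suppose that stage $r$ of cohort $i$ shares its slot with a stage $s>r$ of cohort $i'$.
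Then $i'=i-2^{\ell-r}+2^{\ell-s}\le i-2^{\ell-r-1}$, and cohort $i'$ finishes after slot $i'-1$.
Hence cohort $i'$ is finished before stage $r$ of cohort $i$ is resolved.

\subsection{Resolving a group}

Consider a group in stage $r$, and write $g=g_r$.
Let $\sigma^1,\dots,\sigma^{Cg}$ be its sign vectors.
Let $\mathcal Y$ be the set of vectors, indexed like $y$, that have at most one nonzero entry per bucket, and whose entries are multiples of $1/g$ in $[-g^4,g^4]$.
Every bucket receives a \emph{final value} when it stops being active.
All calls to CountSketch below use separate queries and have failure probability $g^{-2}$.
\begin{enumerate}
\item Consider each bucket that was active in an overlapping group of a higher stage.
From every answer, subtract the final value of that bucket times the sign given in that query to the child it selected.
Call the resulting numbers $z_1,\dots,z_{Cg}$.
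\item Choose $\hat y\in\mathcal Y$ such that $|\langle\sigma^i,\hat y\rangle-z_i|\le2g^{0.1}$ for at least $3/4$ of the indices $i$. If there is none, put $\hat y=0$.
\item Run CountSketch on $y-\hat y$ with $s=\lceil g^{0.9}\rceil$, and add $\hat y$ to the estimates. Call the result $\tilde y$.
\item For each active bucket, take the child $c$ maximizing $|\tilde y(c)|$.
\begin{itemize}
\item If $|\tilde y(c)|\ge3g^{-0.1}$, the bucket selects $c$ and makes it its current cell.
If moreover $r=\ell$, we output the index of $c$, query $y(c)$, and store the answer as the final value.
\item Otherwise the bucket \emph{drops out} and becomes inactive.
We run CountSketch with $s=1$ on the children of its current cell.
The bucket selects the child with the largest absolute estimate, and this estimate, with its sign, is the final value.
\end{itemize}
\end{enumerate}

\subsection{Correctness analysis}

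Assume that $\Phi(x)\le k$, and fix $j$ with $1\le x_j\le3$, if there is one.
All probability bounds below hold both unconditionally and conditionally on the bucket of $j$.

The \emph{dominant} child $c^*$ of a cell is the child of the largest absolute value, with ties broken by index.
For a group, let $y^\circ$ be obtained from $y$ by zeroing the other children and rounding the dominant ones to the nearest multiples of $1/g$.
A group in stage $r$ is \emph{regular} if the following conditions hold.
\begin{enumerate}[(a)]
\item Every cell $Q$ of depth $r-1$ in its buckets satisfies
\[ \sum_{c\ne c^*}y(c)^2\le g^{-10},\qquad |y(Q)-y(c^*)|\le g^{-2},\qquad |y(c^*)|\le g^4. \]
\item In each of its shared queries, its nondominant children together contribute at most $1/g$ in absolute value.
\item In at least $3/4$ of its shared queries, the lower stages together contribute at most $g^{0.1}$ in absolute value.
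\item If $y'\in\mathcal Y$ differs from $y^\circ$ by at least $g^{-0.2}$ in more than $g^{0.9}$ entries, then $|\langle\sigma^i,y'-y^\circ\rangle|\le4g^{0.1}$ for fewer than half of the indices $i$.
\item All its calls to CountSketch succeed.
\end{enumerate}

\begin{lemma}\label{lem:regular}
A group is regular with probability $1-\Oh(g^{-0.04})$, where the hidden constant does not depend on $g_1$.
\end{lemma}
\begin{proof}
Put $f_i=\min(1,x_i^2)$, so that $\sum_i f_i\le6k$.
Put $\bar y(c)=\min(1,y(c)^2)$.
Given the cells, the values of disjoint cells are independent and symmetric, and $\E\bar y(c)\le\sum_{i\in c}f_i$.
For a cell $Q$, let $P(Q)$ be the sum of $\bar y(c)\bar y(c')$ over the ordered pairs of its distinct children.
If a bucket has $B$ cells of depth $r-1$, then the sum of $P(Q)$ over these cells has expectation at most
\[ \frac{(6k/m)^2+2(6k/m)}{B}\le\frac1{g_1^{30}B}\le g^{-30}. \]
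Here the second term in the numerator accounts for conditioning on the bucket of $j$.
Over the whole group, $\E\sum_QP(Q)\le g^{-29}$.

As $c^*$ is dominant, $(\sum_{c\ne c^*}\bar y(c))^2\le P(Q)$.
So the first inequality of (a) fails for some $Q$ with probability at most $g^{-9}$.
Suppose that it holds, and condition on the cells and on the absolute values at depth $r$.
The signs of these values remain independent and uniform.
The fourth moment of $y(Q)-y(c^*)$ is then at most $3P(Q)$.
Thus the second inequality adds at most $3g^{8}g^{-29}$ to the failure probability.

For a bucket $b$ and any fixed depth, let $E_b$ be the sum of the squared values of its cells at that depth.
Let $x|_b$ be the restriction of $x$ to $b$.
By Jensen's inequality over the signs,
\begin{equation}\label{eq:energy}
\E\,E_b^{1/4}\le\E\,\big\|x|_b\big\|_2^{1/2}\le1+\E\,\Phi(x|_b)\le1+k/m+\varphi(3)\le2.
\end{equation}
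Hence the third inequality of (a) fails with probability at most $g\cdot2g^{-2}$.

The sign vectors $\sigma^i$ are drawn after the current cells have been determined.
Given (a), the contribution in (b) has variance at most $g^{-9}$.
So (b) fails with probability at most $Cg\cdot g^{-7}$.

Condition (c) is void for $r=1$.
For $r>1$, a query involves at most $2g_{r-1}=2g^{0.01}$ buckets in lower stages.
Let $I$ be their total contribution.
Subadditivity of the square root, Jensen's inequality, and \eqref{eq:energy} give $\E|I|^{1/2}\le4g^{0.01}$.
Thus $\Pr[\,|I|>g^{0.1}]\le4g^{-0.04}$, and by Markov's inequality (c) fails with probability at most $16g^{-0.04}$.

For (d), fix such a vector $y'$.
By Theorem~\ref{thm:lo}, each index satisfies the inequality independently with probability $\Oh(g^{0.3-0.45})\le g^{-0.1}$.
At least half of them do so with probability at most $2^{Cg}g^{-0.05Cg}\le g^{-0.04Cg}=g^{-(D'+7)g}$.
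A union bound applies, since $|\mathcal Y|\le g^{(D'+6)g}$.
Finally, (e) fails with probability at most $(g+1)g^{-2}$.
\end{proof}

A group \emph{depends on} the overlapping groups of higher stages, and on the groups that contain the buckets of those in still later stages.
It depends on at most $u$ groups of each higher stage $u$.
Call a group \emph{good} if it is regular and all groups on which it depends are good.
Let $p_r$ be the largest probability that a given group of stage $r$ is not good.
Then $p_r\le\Oh(g_r^{-0.04})+\sum_{u>r}up_u$, and downward induction gives
\begin{equation}\label{eq:good}
p_r\le g_r^{-0.03}.
\end{equation}

\begin{lemma}\label{lem:estimate}
In a good group, $\|\tilde y-y\|_\infty\le g^{-0.1}$.
\end{lemma}
\begin{proof}
We use downward induction on the stage $r$.
Take a bucket that was active in an overlapping group of a stage $s>r$.
Its groups in all stages $u\ge s$ are good, so the claim holds for them.
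If the bucket is active in stage $u$ and does not drop out, its selected child has absolute value at least $2g_u^{-0.1}$, and is dominant by (a).
If it drops out in stage $u$, the estimates used for its final value $v$ have error at most $g_u^{-5}+1/k\le2g_u^{-2}$.
In that case, either the selected child is dominant, or $|v|+|y(c^*)|\le8g_u^{-2}$.
By (a), passing from a cell to its dominant child in stage $u$ changes the value by at most $g_u^{-2}$.

Consequently, the amount subtracted for this bucket in Step 1 is within $8g_s^{-2}$ of the contribution of its dominant child in stage $s$.
By (b), the entire overlapping group is cancelled up to an error of $9/g_s$.
These errors sum to at most $1$ over all $s$.

For our own group, (a) and (b) give $y^\circ\in\mathcal Y$, $\|y-y^\circ\|_2\le1$, and $|\langle\sigma^i,y-y^\circ\rangle|\le1$.
By (c), we have $|\langle\sigma^i,y^\circ\rangle-z_i|\le g^{0.1}+3$ for at least $3/4$ of the indices.
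Thus Step 2 finds a vector $\hat y$, and $|\langle\sigma^i,\hat y-y^\circ\rangle|\le4g^{0.1}$ for at least half of the indices.
By (d), at most $g^{0.9}$ entries of $\hat y-y^\circ$ have absolute value $g^{-0.2}$ or more.
Without these entries, the norm of $y-\hat y$ is at most $\sqrt{2g}\,g^{-0.2}+1\le2g^{0.3}$.
By Theorem~\ref{thm:cs}, the error in Step 3 is at most $2g^{-0.15}+1/k\le g^{-0.1}$.
\end{proof}

Now consider the coordinate $j$.
For $1\le r<\ell$, the other coordinates in its cell of depth $r$ have expected total $f_i$ at most $(6k/m)g_{r+1}^{-30}$.
So they contribute more than $1/2$ in absolute value with probability at most $g_{r+1}^{-30}$.
Suppose that this happens for no $r$, and that all groups containing the bucket of $j$ are good.
Then, in each stage, the child containing $j$ has absolute value at least $1/2$.
By (a) and Lemma~\ref{lem:estimate}, it becomes the current cell, and in the end $j$ is output.
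By \eqref{eq:good}, the failure probability is at most $2\sum_r g_r^{-0.03}\le\beta/2$.

\subsection{Query analysis}

There are at most $m/g_\ell+2^\ell$ slots, so the number of shared queries is $\Oh(m+g_\ell^2)=\Oh(k)$.
Step 3 costs $\Oh(\sum_r mg_r^{-0.1}\log g_r)=\Oh(k)$ in total.
Dropping out in stage $r$ costs $\Oh(\log g_r)$.

Suppose that a bucket is active in a stage $r\ge2$ and that its groups in stages $r-1$ and $r$ are good.
Then its current cell has absolute value at least $2g_{r-1}^{-0.1}$.
Its dominant child has absolute value at least $4g_r^{-0.1}$, so the bucket does not drop out.
By \eqref{eq:good}, the expected cost of Step 4 per bucket is $\Oh(\log g_1+\sum_{r\ge2}g_{r-1}^{-0.03}\log g_r)=\Oh(1)$.

The expected total is thus $\Oh(k)$ when $\Phi(x)\le k$.
We abort after $2/\beta$ times this bound, which completes the proof of Theorem~\ref{thm:locate}.

\subsection{Removing the knowledge of $\Phi$}

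\begin{lemma}\label{lem:unknown}
Fix $D$ and $\beta$.
Given $M\ge1$ with $L\le M^D$, and ternary queries with error $M^{-2}$, one can output a list of indices so that the following holds.
The number of queries and the length of the list are always $\Oh(M)$, and they are $\Oh(\Phi(x)+M^{0.9})$ in expectation.
If $\|x\|_1\le M$, then each fixed $j$ with $1\le x_j\le3$ is listed with probability at least $1-\beta$.
\end{lemma}
\begin{proof}
We may assume that $M$ is large, as otherwise we list everything.
Query the sum of all coordinates, and stop if the answer exceeds $M+1$.
Otherwise, $\Phi(x)\le\|x\|_1\le2M$.

Let $Z$ be the sum over a set containing each coordinate independently with probability $\gamma=M^{-1.2}$.
By \eqref{eq:smooth}, the expectation of $\varphi(Z)/\gamma$ is within $2\gamma M^2=2M^{0.8}$ of $\Phi(x)$.
Its second moment is at most $\E Z/\gamma^2\le2M^{2.2}$.
The query error changes $\varphi(Z)/\gamma$ by at most $1$.
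So the average $\hat\Phi\ge0$ of $\lceil M^{0.9}\rceil$ independent measurements satisfies $\E|\hat\Phi-\Phi(x)|=\Oh(M^{0.8})$.

Put $k=\min(2M,\hat\Phi+M^{0.9})$.
Then $\E k=\Oh(\Phi(x)+M^{0.9})$, and $k\ge\Phi(x)$ with probability $1-\Oh(M^{-0.1})$.
Apply Theorem~\ref{thm:locate} with parameters $2D$ and $\beta/2$.
\end{proof}

\section{Sampling edges}\label{sec:sample}

We first sample from an entire graph, and deduce Theorem~\ref{thm:sampling} at the end of the section.

\begin{lemma}\label{lem:basic}
Consider an $N$-vertex graph of total weight $W>0$, without parallel edges.
For an integer $q\ge1$ and $\rho\le qN/W$, a $(\rho,1/q)$-sample of its edges can be drawn with $\Oh(q^{1001}N)$ expected queries.
\end{lemma}

Query the degrees, and rescale the weights so that $W=N^2$ and $\rho\le q/N$.
Write the degree of $v$ as $Nd_v$, so that $\sum_v d_v=2N$.
Let $\theta_0$ be the least power of two that is at least $(C_0q)^{1000}$, for a sufficiently large constant $C_0$.
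An edge is \emph{light} if its weight is below $\theta_0$, \emph{heavy} if its weight is at least $\max(\theta_0,N^{1.05})$, and \emph{medium} otherwise.
We sample the three classes independently.

\subsection{Light and heavy edges}

Give each pair of vertices an independent Poisson number of tickets with mean $\rho\theta_0$, and query the pairs that have a ticket.
For a light edge $e$, keep each ticket with probability $w(e)/\theta_0$.
This produces a $(\rho,0)$-sample of the light edges with $\Oh(q\theta_0N)$ expected queries.

To find the heavy edges at $v$, halve the set of the other vertices recursively, entering only the sets $B$ with $w(\{v\},B)\ge N^{1.05}$.
Over all $v$, this takes $\Oh(N+N^{0.95}\log N)=\Oh(N)$ queries.
We then give the heavy edges independent Poisson multiplicities with means $\rho w(e)$.

\subsection{Medium edges}

The \emph{scale} of an edge $e$ is the power of two $\theta$ with $\theta\le w(e)<2\theta$.
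Fix a scale with $\theta_0\le\theta<N^{1.05}$, and note that $N\ge\theta^{0.95}$.
Put $\mu=\theta^{0.001}\ge C_0q$.
Call $v$ a \emph{hub} if $d_v\ge\theta^{0.1}$.
We divide the medium edges of scale $\theta$ into \emph{types}, and sample all types independently.
An edge incident to a hub belongs to the \emph{star type} of its first hub endpoint, in a fixed order of the vertices.
The remaining edges form the \emph{bulk type}.

A type is sampled by independent \emph{trials}.
A trial begins by choosing disjoint sets of \emph{row} and \emph{column} vertices.
\begin{itemize}
\item In the star type of $v$, the only row vertex is $v$.
Every other vertex is independently a column vertex with probability $\alpha=\mu\theta/(Nd_v)$. We put $\pi=\alpha$.
\item In the bulk type, every vertex that is not a hub is independently a row vertex with probability $\alpha=\sqrt{\mu\theta/2}/N$, a column vertex with probability $\alpha$, and otherwise neither. We put $\pi=2\alpha^2$.
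\end{itemize}
An edge of any weight is \emph{present} if it joins a row vertex with a column vertex, and its \emph{value} is $w(e)/\theta$.
Every edge that can be present is so with probability $\pi$.
We make $J=\lceil2q\theta/(N\pi)\rceil$ trials.
This equals $\lceil2qd_v/\mu\rceil$ for a star type and $\lceil2qN/\mu\rceil$ for the bulk type.
The following facts are checked by substitution.
\begin{enumerate}[(i)]
\item $\alpha\le1/\mu$, $\alpha N\le\theta$, and $J\ge\mu^{99}$.
\item The expected total value of the present edges is at most $\mu$.
\item In the bulk type, condition on an edge being present.
The other present edges at either of its endpoints have expected total value at most $\alpha N\theta^{0.1}/\theta\le\mu^{-399}$.
\end{enumerate}

\paragraph{The array.}
Let $b=\lceil\mu^{0.05}\rceil$, $h=40000$, and $L=b^h\ge\theta^2$.
Give each row or column vertex an independent uniform index in $\{0,\dots,L-1\}$, except that the center of a star gets index $0$.
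Form an $L\times L$ array $X$ by adding the value of each present edge to the entry given by the indices of its endpoints.
Then add a Poisson number of \emph{decoys}, with mean $1$.
Each decoy adds a uniform value from $[1,2]$ to a uniform entry, which in a star type is taken from row $0$.
The decoys are simulated by the algorithm, and are needed only for \eqref{S2}.

For $p\in\{1,\dots,h\}$ and $a\in\{0,\dots,b-1\}$, let $x^{p,a}$ be the sum of those rows of $X$ whose index has $p$th digit $a$ in base $b$.
A ternary query to $x^{p,a}$ is simulated by two queries to the graph.
We deliberately add independent uniform noise from $[-\mu^{-3},\mu^{-3}]$ to each answer.

\paragraph{The search.}
This step sees only the noisy answers.
Apply Lemma~\ref{lem:unknown} to each $x^{p,a}$, with $M=\mu^{1.01}$, $D=h$, and $\beta=0.005/h$.
Query each listed coordinate once more, and \emph{accept} it if the answer is at least $1/2$.
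If a column $j$ is accepted for exactly one digit at every position $p$, these digits spell a row index $i$, and the search \emph{reports} $(i,j)$.
It always makes $\Oh(bM)$ queries, which is at most $\mu^2$ if $C_0$ is large.

\paragraph{The output.}
Suppose that $(i,j)$ is reported, exactly one row vertex has index $i$, and exactly one column vertex has index $j$.
We then query the weight between these two vertices.
If they form an edge $e$ of the current type, we say that $e$ is \emph{found}.
A found edge is added to the sample with probability $\rho w(e)/(J\pi)$, which is at most $1$.

\subsection{Query analysis}

Call the present edges and the decoys \emph{items}.
For each position $p$, inequality \eqref{eq:smooth} bounds $\sum_a\Phi(x^{p,a})$ by the sum of $\varphi$ over the values of the items, plus the sum of the products of values over the pairs of items in a common column.

The second sum has expectation $\Oh(1)$.
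Indeed, by (iii), the pairs of edges sharing a column vertex contribute $\Oh(\mu^{-398})$.
Every other pair falls into a common column with probability $1/L$, and by (ii) and (iii) the products over all pairs have expected sum $\Oh(\mu^2)$.

As $bM^{0.9}=\Oh(\mu^{0.96})$, the expected cost of a trial is
\[ \Oh\Big(\pi\sum_e\varphi\big(w(e)/\theta\big)+\mu^{0.96}\Big), \]
where $e$ ranges over the edges that can be present.
At a fixed scale, an edge can be present in at most two types, each type has $J\pi=\Oh(q\theta/N)$, and there are $\Oh(qN/\mu)$ trials in all.
Moreover, summing over powers of two,
\[ \sum_\theta\theta\,\varphi(w/\theta)\le\sum_{\theta\le w}\sqrt{\theta w}+\sum_{\theta>w}w^2/\theta=\Oh(w). \]
The medium edges therefore cost $\Oh\big(qW/N+qN\sum_\theta\theta^{-0.00004}\big)=\Oh(qN)$ expected queries.

\subsection{Correctness analysis}

Fix a type and one of its edges $e$, and let $R$ be the sample of this type.
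The \emph{free} endpoints of $e$ are both endpoints in the bulk type, and the endpoint other than the center in a star type.
In a trial where $e$ is present, call it \emph{isolated} if:
\begin{itemize}
\item no free endpoint shares its index with another vertex of the same role,
\item the other present edges at the free endpoints have total value at most $\mu^{-6}$, and
\item no decoy lies in the column of $e$.
\end{itemize}
By (i), (iii), and $L\ge\theta^2$, given that $e$ is present, it is isolated with probability $1-\Oh(1/\mu)$.

\paragraph{Condition \eqref{S1}.}
Condition on $e$ being present in a given trial.
The entries of $X$ have expected sum $\mu+\Oh(1)$, so their sum is at most $M$ with probability $1-\Oh(\mu^{-0.01})$.
Suppose that this holds, and that $e$ is isolated and lies in the entry $(i,j)$.
Then $x^{p,a}_j\in[1,3]$ if $a$ is the $p$th digit of $i$, and $x^{p,a}_j\le\mu^{-6}$ otherwise.
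So $(i,j)$ is reported with probability at least $1-h\beta=0.995$.
For large $C_0$, the edge is thus found with probability at least $0.99$.
Summing over the $J$ trials gives \eqref{S1}.

\paragraph{Condition \eqref{S2}.}
The search treats many edges together, so its errors are correlated.
We do not analyze these correlations.
Instead, we show that the search cannot tell $e$ from a decoy.
Choose one of the $J$ trials uniformly, call it \emph{special}, and consider three experiments.
\begin{enumerate}
\item Condition on $e$ being present in the special trial, and do not let this trial add $e$. Call the sample $R_1$.
\item Condition on the free endpoints being neither row nor column vertices in the special trial.
Give this trial an extra decoy, whose value is uniform in a fixed interval $I\subseteq[1,2]$ of length $\mu^{-6}$ containing $w(e)/\theta$. Call the sample $R_2$.
\item Add the extra decoy in the same way, but do not condition. Call the sample $R_3$.
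\end{enumerate}
A trial can add $e$ only if $e$ is present and an independent coin with probability $\rho w(e)/(J\pi)$ succeeds.
Summing over the trials gives
\[ \E\big[R(e)f(R-e)\big]\le\rho\,w(e)\,\E f(R_1). \]
It remains to bound the total variation distance between $R_1$ and $R$.

Couple the first two experiments by using the same choices for all other vertices, decoys, and trials, and by placing the extra decoy in the entry of $e$.
If $e$ is isolated, the two arrays differ by at most $2\mu^{-6}$ in the entrywise $\ell_1$ norm.
The noisy answers to the same query can then be coupled to agree with probability at least $1-\mu^{-3}$.
There are at most $\mu^2$ queries, so the two searches report the same entries with probability at least $1-1/\mu$.
An entry in the row or column of a free endpoint adds nothing in either experiment.
In the first it can only give $e$ or a pair of weight below $\theta$, and in the second no vertex has that index.
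All other entries give the same pairs.
Hence the distance between $R_1$ and $R_2$ is $\Oh(1/\mu)$.

The distance between $R_2$ and $R_3$ is at most $4\alpha\le4/\mu$.

Finally, in the real experiment, the number $P$ of decoys with values in $I$, over all trials, is Poisson with mean $\nu=J\mu^{-6}\ge\mu^2$.
Given $P$, these decoys are independent and each is distributed like the extra decoy.
So the third experiment just replaces $P$ with $P+1$.
The distance between these two variables is $\frac12\E|P/\nu-1|\le1/\mu$.

The total distance is $\Oh(1/\mu)$, which is at most $1/q$ for large $C_0$.
This proves Lemma~\ref{lem:basic}.

\subsection{Sampling between vertex sets}

\begin{proof}[Proof of Theorem~\ref{thm:sampling}]
In the coarse mode, contract the sets $V_i$, delete the other vertices, and apply Lemma~\ref{lem:basic} with parameter $10q$.
The sample is defined as the lift of the result, but the lifting is not carried out.

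In the fine mode, split the sets into \emph{chunks} of size at most $\lceil n/N'\rceil$, using between $N$ and $2N'$ chunks, and contract these.
We have to exclude the edges between chunks of the same set.
To this end, choose $4q^2$ independent uniform two-colorings of $V_1,\dots,V_N$.
Let $w'(e)$ be $2w(e)$ times the fraction of the colorings that separate the endpoints of $e$.
Edges inside a set get weight zero.
For $e\in E'$, we have
\[ w'(e)\le2w(e),\qquad\E\,w'(e)=w(e),\qquad\E|w'(e)-w(e)|\le w(e)/(2q). \]
A query to $w'$ is simulated by two queries to $w$ for each coloring.

Apply Lemma~\ref{lem:basic} to $w'$ with parameter $20q$, or return the empty sample if $w'=0$.
Lift the result by repeated halving within the chunks.
The sample has expected size $\Oh(qN)$, and lifting one element costs $\Oh(\log(2n/N'))$ queries.
Condition \eqref{S1} follows by averaging over $w'$, and \eqref{S2} follows from
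\[ \E\big[R(e)f(R-e)\big]\le\rho\,\E\Big[w'(e)\Big(\E[f(R)\mid w']+\frac1{20q}\Big)\Big]\le\rho\,w(e)\Big(\E f(R)+\frac1q\Big). \]
Both query bounds hold with $K=1003$.
\end{proof}

\section{Lower bound}\label{sec:lower}

The hard instances are stars whose weights have very different magnitudes.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Take a star with leaves $1,\dots,n-1$, and let $M>2$.
Let $U_1,\dots,U_{n-1}$ be independent and uniform in $[1,2]$.
In instance $0$, the edge at leaf $j$ has weight $x_j=M^jU_j$.
Instance $i\ge1$ is the same, except that $x_i=U_i$.
Its only minimum cut separates leaf $i$ from the rest.
Write $\Pr_i$ for probabilities in instance $i$.

Suppose that an algorithm makes $Q$ queries, and let it also query its output.
Each answer is the sum of a subset of the weights, so the queries form a zero-one matrix with $Q+1$ rows.
Call a column of such a matrix $A$ a \emph{pivot} if it is not in the span of the columns with larger indices.
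There are at most $Q+1$ pivots, and each other column is a combination of pivots with larger indices.

Fix $A$, and let $i$ be either $0$ or an index that is not a pivot.
In instance $i$,
\[ Ax=\sum_{p\text{ pivot}}M^p(U_p+\xi_p)A_p, \]
where $A_p$ is the $p$th column.
The numbers $\xi_p$ depend only on the variables $U_j$ for which $j$ is not a pivot, and they tend to zero uniformly as $M\to\infty$.
Thus the distribution of $Ax$ is within total variation distance $o(1)$ of the distribution of $\sum_pM^pU_pA_p$, which does not depend on $i$.

For fixed random bits, whether the algorithm asks exactly the rows of $A$ is determined by $Ax$.
There are finitely many matrices $A$.
Summing over those in which a given leaf $i$ is not a pivot, we get
\[ \Pr\nolimits_i[\,i\text{ is a pivot}\,]\le\Pr\nolimits_0[\,i\text{ is a pivot}\,]+o(1). \]
If the algorithm is correct in instance $i$, the last row is the $i$th unit vector, so $i$ is a pivot.
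Summing over the leaves gives $\frac23(n-1)\le Q+1+o(1)$, and we let $M\to\infty$.
\end{proof}

\section{Open problems}\label{sec:open}

The choice of $\hat y$ in Section~\ref{sec:locate} is made by exhaustive search.

\paragraph{Problem 1.} Can a weighted minimum cut be found with $\Oh(n)$ cut queries in polynomial time?

\bigskip
Repeating our algorithm reduces the error probability to $n^{-c}$, for any constant $c$, at the cost of $\Oh(n\log n)$ queries.

\paragraph{Problem 2.} Do $\Oh(n)$ cut queries suffice for polynomially small error probability?

\end{document}
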